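\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\disc}{\mathrm{disc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
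\newtheorem*{corA}{Corollary \ref{cor:main}}
\newtheorem*{thmB}{Theorem \ref{thm:coh}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\thepart}{\Roman{part}}
\begin{document}

\title{CAP representations for all simple groups not of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct cuspidal automorphic representations of Saito--Kurokawa type on every absolutely simple group that is not of type $A$, over every number field. Hence the naive Ramanujan conjecture fails for all these groups, among them every form of $F_4$, $E_6$, $E_7$ and $E_8$. When the group has discrete series at infinity, our representations give cuspidal cohomology outside the middle degree. We bound it from below in congruence towers by an explicit power of the volume.
\end{abstract}

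\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

Let $F$ be a number field with ad\`ele ring $\A$, and let $G$ be an absolutely simple adjoint group over $F$ which is not of type $A$. It may be an inner or an outer form, isotropic or not. Fix a Borel subgroup and a maximal torus $T$ in the quasi-split inner form $G^*$. Let $\alpha$ be the highest short root, all roots being short in the simply laced case. Thus $\alpha^\vee$ is the highest root of the dual group $\hat G$. The centralizer $M$ of $\alpha^\vee$ in $G^*$ is a Levi factor of a maximal parabolic subgroup $P$, and $\alpha$ extends to a character of $M$. Let $J$ be the adjoint group of $M$, and put
\[ d=\tfrac12(\dim G-\dim J-3),\qquad e=\dim J+d. \]
\begin{center}\small
\begin{tabular}{c|cccccccc}
$G$ & $B_n$ & $C_n$ & $D_n$ & $G_2$ & $F_4$ & $E_6$ & $E_7$ & $E_8$\\ \hline
$J$ & $B_{n-1}$ & $A_1C_{n-2}$ & $A_1D_{n-2}$ & $A_1$ & $B_3$ & $A_5$ & $D_6$ & $E_7$\\
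$e$ & $2n^2-n-1$ & $2n^2-3n+3$ & $2n^2-5n+5$ & $7$ & $35$ & $55$ & $98$ & $189$
\end{tabular}
\end{center}

\begin{definition}\label{def:SK}
An irreducible automorphic representation $\pi$ of $G(\A)$ is of \emph{Saito--Kurokawa type} if there is an irreducible cuspidal automorphic representation $\sigma$ of $M(\A)$, trivial on $\alpha^\vee(\A^\times)$, such that for almost all $v$ the component $\pi_v$ is the unramified constituent of
\[ \Ind_{P(F_v)}^{G^*(F_v)}\bigl(\sigma_v\otimes|\alpha|_v^{1/2}\bigr). \]
\end{definition}

Outside type $B$, such a $\sigma$ is simply a cuspidal representation of $J(\A)$. A cuspidal $\pi$ of Saito--Kurokawa type is CAP with respect to $P$. Its Satake parameter at $v$ has the eigenvalue $q_v^{\pm1}$ on the highest root vector of $\hat G$, where $q_v$ is the order of the residue field. So almost all its local components are nontempered.

For $G=\mathrm{PGSp}_4$ these are the representations of Piatetski-Shapiro \cite{PS}. Together with the examples of \cite{HPS} they showed that cusp forms need not be tempered. Ikeda \cite{I} found a generalization to symplectic groups of higher rank. Yamana \cite{Y} combined the lifting of \cite{IY} with theta correspondences to obtain packets of CAP representations of metaplectic, symplectic and orthogonal groups. For quasi-split classical groups such packets are described by Arthur's classification \cite{A13}.

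Arthur's conjectures \cite{A89} predict that the phenomenon is general. They attach a packet to $\sigma$ for every $G$. The members of the packet should occur according to the root number of $\sigma$ in a symplectic representation of dimension $d$, in the manner of \cite[Conjecture 1.1]{Y}. For exceptional groups there are constructions in special cases, such as \cite{RS,GGJ,GG} for $G_2$ and \cite{KY} for the form of $E_7$ which acts on a tube domain. They depend on a dual pair or on a Fourier expansion, and neither is available for a general group. Our main result removes this restriction.

\begin{thmA}
Let $S_0$ be a finite set of finite places of $F$. Then $G(\A)$ has infinitely many cuspidal automorphic representations of Saito--Kurokawa type which are supercuspidal at every place of $S_0$.
\end{thmA}

\begin{corA}
Every absolutely almost simple group over a number field which is not of type $A$ has infinitely many infinite-dimensional cuspidal automorphic representations that are nontempered at almost all places.
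\end{corA}

Type $A$ cannot be included as a whole, since cusp forms on $\PGL_n$ are expected to be tempered.

The proof also counts the representations. Suppose that $F$ is totally real and that $G(F_v)$ has a compact maximal torus for each real place $v$. Let $r$ be the number of real places at which $G$ is noncompact, and let $2b$ be the dimension of the symmetric space. Fix any finite prime $\fp$, with principal congruence subgroups $K(\fp^j)\subset G(F_\fp)$. For a compact open subgroup $K^\fp$ away from $\fp$, put
\[ Y_j=G(F)\backslash G(\A)/K_\infty^0K^\fp K(\fp^j), \]
where $K_\infty^0$ is a maximal connected compact subgroup at infinity. The volume of $Y_j$ has order $q_\fp^{j\dim G}$.

\begin{thmB}
There are $K^\fp$ and $C>0$ such that, for all large $j$,
\[ \dim H^i_\cusp(Y_j,\C)\geq Cq_\fp^{je}\qquad(i=b-r,\ b-r+2,\ \dots,\ b+r). \]
The bound is attained by representations of Saito--Kurokawa type alone.
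\end{thmB}

For example, every arithmetic quotient of the octonionic hyperbolic plane has congruence covers whose seventh Betti number is at least a constant times $\vol^{35/52}$. For classical groups, nonvanishing and growth of such cohomology have been studied by theta lifting \cite{Li,CM} and by the endoscopic classification \cite{MS}. For hyperbolic $2n$-manifolds our exponent $e/\dim G=(n-1)/n$ is the one that appears in \cite{CM}.

We now describe the proof. The group $G$ has an elliptic endoscopic group $H$ which is isogenous to $\SL_2\times J$. We transfer the representations of $H$ that are trivial on $\SL_2$. Two difficulties arise.

First, the transfer might consist of residues of Eisenstein series. We construct supercuspidal functions on $G(F_v)$ whose transfers detect the trivial representation of $\SL_2$ (Proposition \ref{prop:sc}). They are Fourier transforms of functions concentrated near a singular element with anisotropic centralizer.

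Second, other representations of $H$ might have the same Satake parameters in $G$ and cancel our terms. No classification is available to exclude this. We construct functions at one place whose transfers measure the exponents of the factor $\SL_2$ alone (Proposition \ref{prop:sep}). Together the two constructions give an exact identity between the cuspidal spectra of $G$ and $J$ (Theorem \ref{thm:id}).

Several of the tools are borrowed. Producing supercuspidal functions by Fourier transform goes back to Harish-Chandra (see \cite{BP}). Removing endoscopic terms by a choice of local function is due to Kottwitz and Labesse \cite{K88,Lab}. Removing singular terms by regular functions is due to Flicker \cite{Fl}. The passage to the limit follows Clozel \cite{Cl}. We stabilize only strongly regular elliptic terms, so our results do not depend on the weighted fundamental lemma.

\begin{remark}
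We do not prove Arthur's multiplicity formula for these packets. Theorem \ref{thm:id} computes weighted sums of multiplicities, in which the root number is not visible, and we do not show that every $\sigma$ lifts.
\end{remark}

\section*{Notation}

We write $\Gamma$ and $\Gamma_v$ for the absolute Galois groups of $F$ and $F_v$. For finite $v$ we denote by $\fo$, $\varpi$ and $q$ the ring of integers, a uniformizer and the order of the residue field. A finite place is \emph{split} if $G$ is split over $F_v$. We count $C_2=B_2$ as type $B$. Parabolic induction and the Jacquet functors $r_P$ are normalized.

Test functions are smooth and compactly supported. At archimedean places they are also finite under a maximal compact subgroup. We write $O_\gamma$ and $SO_\gamma$ for orbital and stable orbital integrals. They are called normalized when multiplied by $|D^L(\gamma)|^{1/2}$, where $D^L$ is the Weyl discriminant of the ambient group $L$.

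A test function on a semisimple $p$-adic group is \emph{cuspidal} if its regular nonelliptic orbital integrals vanish. Equivalently, its trace vanishes on every properly induced representation. It is \emph{supercuspidal} if $\int_Nf(xny)\,dn=0$ for all $x,y$ and all unipotent radicals $N$ of proper parabolic subgroups. A supercuspidal function acts by zero on every properly induced representation.

\part{Local theory}

\section{The endoscopic group of the highest root}\label{sec:2}

The group $\hat G$ is simply connected, and we fix a $\Gamma$-stable pinning of it. Write $\theta$ for $\alpha^\vee$ viewed as a root of $\hat G$, and put
\[ s=\theta^\vee(-1). \]
Since the type is not $A$, exactly one simple root $\beta_0$ of $\hat G$ is not orthogonal to $\theta$. For any root $\beta$, the integer $\langle\beta,\theta^\vee\rangle$ is the coefficient of $\beta_0$ in $\beta$. It lies in $\{0,\pm1\}$ unless $\beta=\pm\theta$.

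The centralizer $\hat H$ of $s$ is connected. Its roots are $\pm\theta$ and the roots of $\hat M$, so it is semisimple. A pinned automorphism fixes the highest root vector outside type $A_{2n}$. Hence $\Gamma$ preserves a pinning of $\hat H$. Thus $s$ and ${}^LH=\hat H\rtimes W_F\subset{}^LG$ define an endoscopic datum, which is elliptic over $F$ and over every $F_v$. We denote both the datum and its quasi-split group by $H$.

The group $H$ contains $M$ as a Levi subgroup, and $\dim G-\dim H=2d$. Its Weyl group $W_H$ is the stabilizer of $\{\pm\alpha\}$ in the Weyl group $W$ of $G$. Let $H_1$ be the simple factor of $H$ with roots $\pm\alpha$. Then $H/H_1=J$, and $\fh=\fh_1\oplus\fj$ on Lie algebras. Outside type $B$ the cocharacter $\alpha^\vee$ is primitive and $H_1=\SL_2$. In type $B$ we have $H=\PGL_2\times J$. In both cases $\SL_2$ maps onto $H_1$, and we omit this map from the notation.

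\begin{lemma}\label{lem:21}
\begin{enumerate}
\item If $v$ is finite, every elliptic maximal torus of $H$ over $F_v$ transfers to $G$. If $v$ is archimedean, a fundamental torus of $H$ transfers to a fundamental torus of $G$.
\item There are infinitely many finite places $v$ with the following property: an elliptic endoscopic datum of $G$ which is equivalent to $H$ over $F_v$ is equivalent to $H$ over $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Elliptic tori of $G^*$ over a $p$-adic field, and fundamental tori over $\R$, transfer to every inner form \cite[\S10]{K86}. Since $H$ is semisimple, its elliptic tori are elliptic in $G^*$. The fundamental torus of a quasi-split real group is the twist of $T$ by the longest Weyl element. The longest element of $W$ sends $\alpha$ to $-\alpha$, so it is also the longest element of $W_H$. This proves (1), the complex case being clear.

Let $(s',\mathcal H')$ be an elliptic datum. As $G$ is adjoint, $\ker^1(F,Z(\hat G))$ is trivial. After multiplying $s'$ by a central element we may therefore assume that $\mathcal H'$ centralizes $s'$. Semisimple centralizers in $\hat G$ are connected, so $\mathcal H'$ is the full centralizer of $s'$ in ${}^LG$. If the datum is equivalent to $H$ over $F_v$, then $s'$ is conjugate to $zs$ with $z\in Z(\hat G)^{\Gamma_v}$.

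In type $D_4$ every element of $Z(\hat G)s$ is conjugate to $s$, and we may take $z=1$. In the other types $\Gamma$ acts through a cyclic group, and we choose $v$ with $Z(\hat G)^{\Gamma_v}=Z(\hat G)^\Gamma$. In either case the centralizer of $zs$ in ${}^LG$ is ${}^LH$, which proves (2).
\end{proof}

Let $\Delta=\Delta_v$ be the transfer factors of \cite{LS87}. They include the term $|D^G/D^H|^{1/2}$, and we normalize them so that their product is the canonical adelic factor. A test function $h$ on $H(F_v)$ is a \emph{transfer} of $f$ if
\begin{equation}\label{eq:tr}
SO_\delta(h)=\sum_\gamma\Delta(\delta,\gamma)O_\gamma(f)
\end{equation}
for all strongly $G$-regular $\delta$. A semisimple $\delta$ is \emph{$(G,H)$-regular} if every root of $G$ that is trivial on $\delta$ is a root of $H$. The following facts hold for every reductive group and endoscopic datum, with $2d$ the difference of the dimensions.

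\begin{proposition}\label{prop:known}
\begin{enumerate}
\item \textup{(\cite{Sh,CD,W,N,Ha})} Transfers exist and are compatible with parabolic induction. For almost all $v$, the homomorphism of spherical Hecke algebras dual to ${}^LH\subset{}^LG$ is a transfer. Archimedean transfer is continuous and respects infinitesimal characters. It takes stable tempered characters to linear combinations of tempered characters.
\item \textup{(\cite[\S2.4]{LS90})} The factor $\Delta$ extends continuously, without zeros, to $(G,H)$-regular $\delta$. Formula \eqref{eq:tr} remains true for such $\delta$ if each orbital integral is multiplied by the Kottwitz sign of the connected centralizer.
\item \textup{(\cite{W,N})} Let $v$ be finite. Transfer exists on the Lie algebras and is compatible with $\exp$ near $0$. One has $\Delta(tX_H,tX)=|t|^d\Delta(X_H,X)$ for $t\in F_v^{\times2}$. Transfer commutes with the Fourier transform up to a nonzero constant.
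\item \textup{(\cite[Proposition 3.5]{A96})} Let $v$ be finite. Modulo functions with vanishing orbital integrals, the space of cuspidal functions is a direct sum indexed by the elliptic endoscopic data. The summand of a datum transfers to zero on all other data. For a quasi-split group, the summand of the trivial datum consists of the cuspidal functions whose orbital integrals are constant on stable classes. It realizes every family of stable orbital integrals that vanishes on the nonelliptic regular set.
\end{enumerate}
\end{proposition}

If $v$ is split, the descent of transfer factors to the common Levi subgroup $M$ gives a constant $c_v\neq0$ such that
\begin{equation}\label{eq:levi}
\Delta(\delta,\gamma)=c_v\,|D^G(\gamma)/D^H(\delta)|^{1/2}
\end{equation}
whenever $\delta,\gamma\in M(F_v)$ are stably conjugate in $M$.

We must also keep track of the automorphisms of the datum. Call a simple factor of $H$ \emph{special} if the roots of its dual are $\pm\theta'$, where $\theta'$ is long and $\theta'^\vee(-1)\in Z(\hat G)s$. The normalizer in ${}^LG$ of the root subgroup $\SL_2$ of $\theta$ is ${}^LH$. So if the factor of $\theta'$ is defined over $F$, an element of $\hat G$ that carries the root subgroup of $\theta$ to that of $\theta'$ normalizes ${}^LH$. It defines an automorphism of the datum, and hence a pinned automorphism $\lambda$ of $H$ which carries $H_1$ to the given factor.

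Let $\Lambda$ be the set of these automorphisms, one for each special factor defined over $F$. Define $\Lambda_v$ in the same way over $F_v$. In types $E$, $F$ and $G$ both sets are $\{1\}$. An automorphism of the datum changes the transfer factor by a constant and a character \cite[I.2.6]{MW}:
\begin{equation}\label{eq:aut}
\Delta_v(\lambda\delta,\gamma)=\varepsilon_v(\lambda)\,\omega_{\lambda,v}(\delta)\,\Delta_v(\delta,\gamma).
\end{equation}
For $\lambda\in\Lambda$ the character $\prod_v\omega_{\lambda,v}$ is automorphic, and $\prod_v\varepsilon_v(\lambda)=1$ because the adelic factor is canonical. If $v$ is split, then $\varepsilon_v(\lambda)=1$ and $\omega_{\lambda,v}=1$. This follows from \eqref{eq:levi} on $T(F_v)$, where $\lambda$ acts as an element of $W$.

\section{Supercuspidal functions}\label{sec:3}

Fix a place $v$ and put $k=F_v$. For a test function $h$ on $H(k)$ define
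\[ \ell(h)=\ell_v(h)=\int_{\SL_2(k)}h(y)\,dy, \]
where $\vol\SL_2(\fo)=1$ if $v$ is finite. The Weyl integration formula for $\SL_2$ gives
\begin{equation}\label{eq:ell}
\ell(h)=\int SO_y(h)\,d\mu(y).
\end{equation}
Here $\mu$ is a measure of positive density on the regular stable classes of $\SL_2(k)$, and $SO_y$ is taken in $H$. Thus $\ell$ is a stable distribution. It is unchanged when $h$ is multiplied by a character of $H(k)$. So if $h$ is a transfer, \eqref{eq:aut} gives
\begin{equation}\label{eq:ellaut}
\ell(h\circ\lambda)=\varepsilon_v(\lambda)\,\ell(h).
\end{equation}

\begin{lemma}\label{lem:arch}
If $v$ is archimedean, some test function on $G(k)$ has a transfer $h$ with $\ell(h)\neq0$.
\end{lemma}

\begin{proof}
Take $y_0\in\SL_2(k)$ of infinite order in a fundamental torus of $H$. Let $\gamma_0\in G(k)$ be its image under an embedding given by Lemma \ref{lem:21}(1). The powers of $y_0$ are Zariski dense in the image of $\alpha^\vee$. Hence $y_0$ is $(G,H)$-regular, and an element of $W$ which sends $y_0$ into that image lies in $W_H$.

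Let $f\geq0$ be smooth, with $f(\gamma_0)>0$ and support close to $\gamma_0$. Apply Proposition \ref{prop:known}(2) to \eqref{eq:ell}. By the previous paragraph, every pair $(y,\gamma)$ that contributes is close to $(y_0,\gamma_0)$, up to stable conjugacy of $y$ in $H$ and conjugacy of $\gamma$. Moreover $\gamma$ can be taken central in $G_{\gamma_0}$. All the terms therefore have nearly the same argument, and $\ell(h)\ne0$. By continuity we may replace $f$ by a function finite under a maximal compact subgroup.
\end{proof}

\begin{proposition}\label{prop:sc}
Let $v$ be finite and put $t=\varpi^{2m}$. There are $\psi_G\in C_c^\infty(\fg(k))$ and $\psi_H\in C_c^\infty(\fh(k))$ such that, for all large $m$, the functions
\[ f_m(\exp X)=\psi_G(t^{-1}X),\qquad h_m(\exp X)=|t|^d\psi_H(t^{-1}X), \]
extended by zero, have the following properties.
\begin{enumerate}
\item $f_m$ is supercuspidal, and $h_m$ is a transfer of $f_m$.
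\item $\ell(h_m)=C|t|^{d+3}$, where $C\neq0$ is independent of $m$.
\item For each irreducible $\pi$, the trace $\tr\pi(f_m)$ vanishes for all but finitely many $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an elliptic maximal torus of $H$, and write its Lie algebra as $\ft_1\oplus\ft'\subset\fh_1\oplus\fj$. Call $X'\in\fj(k)$ \emph{generic} if $\pm\alpha$ are the only roots of $G$ that vanish on $(0,X')$. Generic elements form a dense open set of full measure in $\fj(k)$, and they are $(G,H)$-regular. Take a generic $Y'\in\ft'(k)$. By Lemma \ref{lem:21}(1) the element $(0,Y')$ has an image $Y\in\fg(k)$. The centralizer $G_Y$ is connected, has roots $\pm\alpha$, and has anisotropic center.

We claim that $Y$ can be chosen in its stable class so that $G_Y$ is anisotropic. The conjugacy classes in the stable class are indexed by
\[ \ker\bigl(H^1(k,G_Y)\to H^1(k,G)\bigr). \]
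By \cite[Theorem 1.2]{K86} this is the character group of the finite group $Z(\hat G_Y)^{\Gamma_v}/Z(\hat G)^{\Gamma_v}$. The inner form of the centralizer is determined by the image in $H^1(k,(G_Y)_{\mathrm{ad}})=\{\pm1\}$. By functoriality, this image is the value of the character at $\theta^\vee(-1)=s$. Since $s\notin Z(\hat G)$, both values occur. This proves the claim.

With this choice $Y$ lies in no proper parabolic subalgebra defined over $k$, since otherwise it would centralize a nontrivial split torus. The union of these subalgebras is closed in $\fg(k)$. Let $\varphi$ be the characteristic function of a small compact open neighbourhood $\Omega$ of $Y$ which misses this union, and let $\varphi^H$ be a transfer of $\varphi$. Put $\psi_G=\hat\varphi$. By Proposition \ref{prop:known}(3), a nonzero multiple $\psi_H$ of the Fourier transform of $\varphi^H$ is a transfer of $\psi_G$. The same proposition shows that $h_m$ is a transfer of $f_m$.

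Since $\varphi$ vanishes on every proper parabolic subalgebra, $\psi_G$ has integral zero over every translate of the nilradical of such a subalgebra. A function with this property and with sufficiently small support lifts through $\exp$ to a supercuspidal function \cite{BP}. This gives (1). As $\varphi$ vanishes on the nilpotent cone, (3) follows from the local character expansion.

The orthogonal complement of $\fh_1$ in $\fh$ is $\fj$. Hence $\ell(h_m)$ is a fixed nonzero multiple of
\[ |t|^{d+3}\int_{\fj(k)}\varphi^H(0,X')\,dX'. \]
By the Weyl integration formula and Proposition \ref{prop:known}(2), this integral is the integral of
\begin{equation}\label{eq:sum}
\sum_X\Delta\bigl((0,X'),X\bigr)\,e(G_X)\,O_X(\varphi)
\end{equation}
against a positive measure on the generic stable classes $X'$. Here $e(G_X)$ is the Kottwitz sign.

Consider a nonzero term of \eqref{eq:sum}. As $\Omega$ is small, $X$ is conjugate to $Y+Z$ with $Z\in\fg_Y(k)$ small. One pair of roots vanishes on $Y+Z$, and it must be the pair of roots of $G_Y$. So $Z$ lies in the center of $\fg_Y$, which we identify with $\ft'$. Now $(0,X')$ and $(0,Y'+Z)$ define the same $W$-orbit. An element of $W$ relating them preserves $\{\pm\alpha\}$ and hence lies in $W_H$. Thus $X'$ is stably conjugate to $Y'+Z$, and the term equals
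\[ \Delta\bigl((0,Y'+Z),Y+Z\bigr)\,e(G_Y)\,O_{Y+Z}(\varphi). \]
By continuity of $\Delta$, all nonzero terms have nearly the same argument. They occur for an open set of $X'$. This proves (2).
\end{proof}

\begin{lemma}\label{lem:phi}
Let $v$ be finite. There is a supercuspidal function $\phi$ on $J(k)$, with arbitrarily small support and $\phi(1)>0$, whose regular orbital integrals are constant on stable classes.
\end{lemma}

\begin{proof}
Take a regular elliptic stable class in $\fj(k)$. Choose a nonzero function $\varphi\geq0$, supported near representatives of its conjugacy classes, whose orbital integrals are constant on stable classes. Its transfers to the proper endoscopic data of $J$ vanish. By Proposition \ref{prop:known}(3) the same is true of $\hat\varphi$. Also $\hat\varphi(0)>0$. Rescale $\hat\varphi$ and lift it through $\exp$, as in the previous proof.
\end{proof}

\section{Jacquet modules and transfer}\label{sec:4}

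In this section $v$ is a split place and $k=F_v$. Let $L$ be $G$ or $H$, and let $Q=M_QN_Q$ be a standard parabolic subgroup of $L$. Let $M_Q^+$ be the open set of $x\in M_Q(k)$ such that the eigenvalues of $\Ad(x)$ have absolute value $1$ on $\mathrm{Lie}\,M_Q$ and absolute value less than $1$ on $\mathrm{Lie}\,N_Q$.

An element $x\in M_Q^+$ determines the pair $(Q,M_Q)$. Hence $L(k)\times^{M_Q(k)}M_Q^+\to L(k)$ is an open embedding. For the same reason, the conjugacy classes in the stable class of $x$ are the same in $L$ and in $M_Q$. Given $\varphi\in C_c^\infty(M_Q^+)$, we can therefore choose a test function $[\varphi]_L$, supported on the conjugates of $M_Q^+$, whose normalized orbital integrals on $M_Q^+$ are those of $\varphi$. Casselman's theorem on characters and Jacquet modules \cite{Ca}, together with the Weyl integration formula, gives
\begin{equation}\label{eq:cas}
\tr\pi([\varphi]_L)=\tr\,(r_Q\pi)(\varphi)
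\end{equation}
for every irreducible representation $\pi$ of $L(k)$.

We first take $Q$ to be the Borel subgroup. For $\mu\in X_*(T)$ let $1_\mu$ be the characteristic function of $\mu(\varpi)T(\fo)$, where $\vol T(\fo)=1$. Let $W^H$ be the set of elements of $W$ which carry the dominant chamber of $G$ into that of $H$. Let $I$ and $I_H$ be the standard Iwahori subgroups.

\begin{lemma}\label{lem:reg}
Let $\mu$ be strictly dominant. Then $c_v\sum_{x\in W^H}[1_{x\mu}]_H$ is a transfer of $[1_\mu]_G$, and both functions are supported on strongly $G$-regular elements. Their traces on irreducible representations $\tau$ of $H(k)$ and $\pi$ of $G(k)$ are finite linear combinations of characters of $\mu$. These combinations vanish if there is no Iwahori-fixed vector. Their values at $\mu=0$ are $c_v|W^H|\dim\tau^{I_H}$ and $\dim\pi^I$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:levi} and the triviality of the stabilizer of $\mu$ in $W$. The rest follows from \eqref{eq:cas}, since the Iwahori invariants of a representation are isomorphic to the $T(\fo)$-invariants of its Jacquet module.
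\end{proof}

Next we take the parabolic subgroups $P\subset G$ and $P_H\subset H$ with Levi factor $M$. Put $z=\alpha^\vee(\varpi)$, a central element of $M(k)$. Let $\phi$ be as in Lemma \ref{lem:phi}, with support in a small compact open subgroup. For $x\in M(k)$ with image $\bar x\in J(k)$, put
\[ \phi_0(x)=\begin{cases}\phi(\bar x)&\text{if }|\alpha(x)|=1,\\ 0&\text{otherwise,}\end{cases}\qquad \phi_n(x)=\phi_0(z^{-n}x). \]
For $n\geq1$ the function $\phi_n$ is supported in $M^+$, for both $G$ and $H$. If $\pi$ is an irreducible representation of $L(k)$, then \eqref{eq:cas} gives
\begin{equation}\label{eq:exp}
\tr\pi([\phi_n]_L)=\sum_\varrho\omega_\varrho(z)^n\tr\varrho(\phi_0).
\end{equation}
The sum is over the irreducible subquotients $\varrho$ of the Jacquet module, and $\omega_\varrho$ is the central character. We write $a(\pi)$ for the coefficient of $q^n$ in \eqref{eq:exp}.

The Jacquet module has length at most $|W|$. Only supercuspidal $\varrho$ in finitely many inertial classes contribute to \eqref{eq:exp}. Hence $a(\pi)$ is bounded independently of $\pi$. Moreover there is a compact open subgroup, independent of $n$, such that \eqref{eq:exp} vanishes unless $\pi$ has a vector fixed by it.

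\begin{proposition}\label{prop:sep}
\begin{enumerate}
\item The function $c_v\sum_{\lambda\in\Lambda_v}[\phi_n]_H\circ\lambda^{-1}$ is a transfer of $[\phi_n]_G$.
\item Let $\tau$ be an irreducible unitary representation of $H(k)$ with $a(\tau)\neq0$. Then $\SL_2(k)$ acts trivially on $\tau$, and $\tau$ is supercuspidal on every other simple factor. It is not a constituent of a representation induced from a unitary representation of a proper Levi subgroup.
\item Put $g=q^{-1}[\phi_1]_H$. If $\SL_2(k)$ acts trivially on $\tau$, then
\[ a(\tau)=\tr\tau(g)=\tr\,(\tau|_{M(k)})(\phi_0). \]
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the right side of \eqref{eq:tr} is nonzero for $f=[\phi_n]_G$. Then $\delta$ matches an element $\gamma\in M^+$ whose centralizer $T_\gamma$ is elliptic in $M$. The matching identifies $\hat T_\gamma$ with the maximal torus of $\hat H$. It carries $\alpha^\vee\in X_*(T_\gamma)$ to a long root $\theta'$ of $\hat G$, and $\hat M$ to the centralizer $\hat M'$ of $\theta'^\vee$.

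The orbital integrals of $\phi_n$ are constant on the stable class of $\gamma$. So $s$ must define the trivial character of $\ker(H^1(k,T_\gamma)\to H^1(k,M))$. As $T_\gamma$ is elliptic in $M$, this means that $s\in Z(\hat M')$. An element of $Z(\hat M')$ acts on a root $\beta$ by $\zeta^{\langle\beta,\theta'^\vee\rangle}$ for some $\zeta\in\C^\times$. Since $s$ is a noncentral involution, $\zeta=-1$. Thus $s\in Z(\hat G)\theta'^\vee(-1)$, and $\theta'$ belongs to a special factor $\lambda(H_1)$.

It follows that $\lambda^{-1}\delta$ is stably conjugate to an element of $M^+\subset H(k)$, for a unique $\lambda\in\Lambda_v$. For such elements the required equality follows from \eqref{eq:levi} and \eqref{eq:aut}. This proves (1).

The functor $r_{P_H}$ is the Jacquet functor of the factor $\SL_2$. The pullback of $\tau$ to the simply connected cover of $H$ is a finite sum of irreducible unitary representations, permuted transitively by $H(k)$. The exponents of an irreducible unitary representation of $\SL_2(k)$ have absolute value less than $q$ at $z$, unless the representation is trivial. For the trivial representation the exponent takes the value $q$. This gives (3) and the first assertion of (2). The second assertion holds because $\phi$ is supercuspidal.

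Hence the only nonzero proper Jacquet module of $\tau$ is $r_{P_H}\tau$, and its central character is not unitary. A constituent of a unitarily induced representation is a direct summand, so it has a unitary central exponent by Frobenius reciprocity. This proves the last assertion.
\end{proof}

\part{Global theory}

\section{A trace identity}\label{sec:5}

Let $L$ be a connected semisimple group over $F$. The discrete part of the trace formula has the form
\[ I^L_\disc(f)=\sum_\pi a^L_\disc(\pi)\tr\pi(f), \]
and it converges absolutely \cite{FLM}. It is the trace on $L^2_\disc(L(F)\backslash L(\A))$, plus a linear combination of characters of constituents of representations unitarily induced from proper Levi subgroups. Only finitely many $\pi$ with given infinitesimal character, level and $K_\infty$-type occur. If some $f_v$ is supercuspidal, then $I^L_\disc(f)$ is the trace of $f$ on the cusp forms.

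\begin{proposition}\label{prop:tf}
Let $f=\otimes_vf_v$ be a test function on $L(\A)$ which is cuspidal at two finite places.
\begin{enumerate}
\item \textup{(\cite[Theorem 7.1]{A88}, \cite[Theorem 8.2]{A86})} We have
\[ I^L_\disc(f)=\sum_\gamma a^L(S,\gamma)\,O_\gamma(f_S). \]
The sum is over a finite set of classes of $L(F)$. This set and the large set of places $S$ can be kept fixed while the support of $f$ stays in a compact set and $f$ varies at finitely many given places. For semisimple $\gamma$ the coefficient is the usual volume if $\gamma$ is elliptic, and zero otherwise.
\item \textup{(\cite{L}, \cite[\S6.4]{KS})} The strongly regular terms of this sum add up to
\[ \sum_{L'}\iota(L,L')\,ST^{L'}(f^{L'}). \]
Here $L'$ runs over the elliptic endoscopic data and $\iota(L,L')>0$, with $\iota(L,L)=1$ for quasi-split $L$. The distribution $ST^{L'}$ is the Tamagawa number of $L'$ times the sum of the stable orbital integrals at the elliptic strongly $L$-regular stable classes.
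\end{enumerate}
\end{proposition}

Choose distinct finite places $\fp,v_1,v_2,u,w$, where $v_1$ is as in Lemma \ref{lem:21}(2) and $u,w$ are split. Let $S$ be a finite set which contains these places and the archimedean ones. Take it so large that outside $S$ everything is unramified and the fundamental lemma holds. For $v\neq u,w$ take test functions $f_v$ with transfers $h_v$, subject to the following conditions.
\begin{itemize}
\item $f_\fp$ is supercuspidal.
\item For $i=1,2$, the function $f_{v_i}$ is cuspidal and lies in the summand of $H$. The function $h_{v_i}$ is cuspidal, with orbital integrals constant on stable classes. Such a transfer exists by Proposition \ref{prop:known}(4).
\item Outside $S$, both $f_v$ and $h_v$ are the units of the spherical Hecke algebras.
\end{itemize}

Let $\nu$ be an infinitesimal character of $G$ at infinity, and $c=(c_v)_{v\notin S}$ a family of Satake parameters for $G$. Let $\Pi(\nu,c)$ be the set of cuspidal representations of $G(\A)$ with these invariants, and let $m(\pi)$ denote the cuspidal multiplicity.

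For $\lambda\in\Lambda$ let $\cA_\lambda$ be the subspace of $L^2_\disc(H(F)\backslash H(\A))$ fixed by $\lambda(\SL_2(\A))$. Let $\cA_\lambda(\nu,c)$ be the part of it whose invariants map to $(\nu,c)$. Put
\[ h^\lambda=\Bigl(\bigotimes_{v\neq u,w}h_v\Bigr)\otimes e_{I_H}\otimes(g\circ\lambda^{-1}). \]
Here $e_{I_H}$ is the idempotent of the Iwahori subgroup at $u$, and $g$ is the function of Proposition \ref{prop:sep}(3) at $w$.

\begin{theorem}\label{thm:id}
There is a constant $C_1\neq0$, independent of the functions, such that for all $(\nu,c)$
\[ \sum_{\pi\in\Pi(\nu,c)}m(\pi)\,a(\pi_w)\dim\pi_u^I\prod_{v\neq u,w}\tr\pi_v(f_v)=C_1\sum_{\lambda\in\Lambda}\tr\bigl(h^\lambda\,|\,\cA_\lambda(\nu,c)\bigr). \]
If the right side is nonzero, then every member of $\Pi(\nu,c)$ is of Saito--Kurokawa type.
\end{theorem}

\begin{proof}
Put $f_u=[1_\mu]_G$ and $f_w=[\phi_n]_G$, with $\mu$ strictly dominant and $n\geq1$. Let $h_u$ and $h_w$ be the transfers given by Lemma \ref{lem:reg} and Proposition \ref{prop:sep}(1). Apply Proposition \ref{prop:tf} to $f$ and to $h$.

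Because of the place $u$, only strongly $G$-regular classes contribute on either group. Because of the place $v_1$, only the datum $H$ contributes for $G$, and only the trivial datum contributes for $H$. Therefore
\begin{equation}\label{eq:GH}
\sum_{\pi\text{ cuspidal}}m(\pi)\tr\pi(f)=\iota(G,H)\,ST^H(h)=\iota(G,H)\,I^H_\disc(h).
\end{equation}

We next separate the invariants. Identity \eqref{eq:GH} remains true if the units outside $S$ are replaced by any spherical function $f^S$ and its transfer. It also remains true if one of Arthur's multipliers $\beta$ \cite{A83} is applied to $f$ and $h$ at infinity. These operations multiply each term by $\hat\beta(\nu)\hat f^S(c)$. All the representations which occur are unitary and contain a $K_\infty$-type from a fixed finite set. Their invariants thus lie in a locally compact space on which these products, for smooth $\beta$, vanish at infinity, separate points and span a self-adjoint algebra without common zeros. Both sides converge absolutely. By the Stone--Weierstrass theorem, \eqref{eq:GH} holds for each $(\nu,c)$ separately.

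Fix $(\nu,c)$. The level of a contributing representation is bounded independently of $\mu$ and $n$, so both sides are now sums over fixed finite sets. By Lemma \ref{lem:reg} and \eqref{eq:exp} they are finite linear combinations of characters of $(\mu,n)\in X_*(T)\times\Z$. They agree on a subsemigroup which generates this group, so their coefficients agree. Take the coefficient of $q^n$ and then put $\mu=0$. The left side becomes the left side of the theorem. The right side becomes a nonzero constant times
\begin{equation}\label{eq:Hside}
\sum_{\lambda\in\Lambda_w}\sum_\tau a^H_\disc(\tau)\,a(\tau_w\circ\lambda)\dim\tau_u^{I_H}\prod_{v\neq u,w}\tr\tau_v(h_v).
\end{equation}

Consider a nonzero term of \eqref{eq:Hside}. By Proposition \ref{prop:sep}(2) the induced terms of $I^H_\disc$ do not involve $\tau$. So $a^H_\disc(\tau)$ is the multiplicity of $\tau$ in the discrete spectrum. Moreover $\lambda(\SL_2(F_w))$ acts trivially on $\tau$. Let $H_2$ be the $F$-simple factor of $H$ which contains $\lambda(H_1)$. By strong approximation, the adelic points of the simply connected cover of $H_2$ act trivially on $\tau$. But $\tau_w$ is supercuspidal on every simple factor other than $\lambda(H_1)$. Hence $H_2=\lambda(H_1)$. This means that $\lambda\in\Lambda$ and that $\tau$ occurs in $\cA_\lambda$. By Proposition \ref{prop:sep}(3), the sum \eqref{eq:Hside} equals $\sum_{\lambda\in\Lambda}\tr(h^\lambda\,|\,\cA_\lambda(\nu,c))$.

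Finally, suppose that some $\tau\subset\cA_\lambda(\nu,c)$ contributes. Composing with $\lambda$ and twisting by an automorphic character, we may assume that $\lambda=1$. Then $\tau$ comes from a discrete representation of $J(\A)$, tensored in type $B$ with a quadratic character of $\PGL_2(\A)$. This representation of $J(\A)$ is supercuspidal at $w$, hence cuspidal. So $\sigma=\tau|_{M(\A)}$ is cuspidal and trivial on $\alpha^\vee(\A^\times)$. Each $\tau_v$ is a quotient of $\Ind_{P_H}^H(\sigma_v\otimes|\alpha|_v^{1/2})$. Thus $c$ has the form required by Definition \ref{def:SK}.
\end{proof}

\section{CAP representations for simple groups}\label{sec:6}

We now shrink the support at $\fp$. Let $t=\varpi_\fp^{2m}$.

\begin{lemma}\label{lem:asy}
Let $h=\otimes_vh_v$ be a test function on $H(\A)$ with $h_{v_1}$ cuspidal and $h_w=g$. Suppose that $h_\fp(\exp X)=|t|^d\psi(t^{-1}X)$ for a fixed $\psi$, and that the other factors do not depend on $m$. In type $B$ assume further:
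\begin{itemize}
\item[$(*)$] if $y\in H_1(\A)=\PGL_2(\A)$ satisfies $h(y)\neq0$ and $\det y\in F^\times\A^{\times2}$, then $\det y\in\A^{\times2}$.
\end{itemize}
Then, as $m\to\infty$,
\[ \tr(h\,|\,\cA_1)=C_0\prod_v\ell_v(h_v)+o(|t|^{d+3}), \]
where $C_0>0$ depends only on the measures. Moreover $\ell_w(g)>0$.
\end{lemma}

\begin{proof}
Suppose first that the type is not $B$. Then $\cA_1$ is the discrete spectrum of $J$, and $h$ acts on it through the function $\bar h$ obtained by integrating over $\SL_2(\A)$. We have $\bar h_v(1)=\ell_v(h_v)$.

The function $\bar h_{v_1}$ is cuspidal, because a properly induced representation of $J(F_{v_1})$ pulls back to a properly induced representation of $H(F_{v_1})$. By Proposition \ref{prop:sep}(3), the function $\bar g$ has the same traces as a positive multiple of $\phi$. We may replace $\bar g$ by that multiple, and $\ell_w(g)>0$ by the Plancherel formula. Since $\phi$ is supercuspidal, Proposition \ref{prop:tf}(1) gives
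\[ \tr(h\,|\,\cA_1)=\sum_\gamma a^J(S,\gamma)\,O_\gamma(\bar h_S), \]
a sum over a finite set independent of $m$.

We have $\bar h_\fp(\exp X)=|t|^{d+3}\bar\psi(t^{-1}X)$ for a fixed function $\bar\psi$. So for large $m$ only unipotent classes contribute. By the homogeneity of nilpotent orbital integrals, a unipotent class of dimension $2i$ contributes a constant multiple of $|t|^{d+3+i}$. The class $\gamma=1$ gives the main term.

In type $B$ we have $\cA_1=\bigoplus_\chi(\chi\circ\det)\otimes L^2_\disc(J(F)\backslash J(\A))$, where $\chi$ runs over the Hecke characters with $\chi^2=1$. Only those in a fixed finite set contribute. Apply the argument above to the integral of $(\chi\circ\det)h$ over $\PGL_2(\A)$. The main term is a positive multiple of
\[ \sum_\chi\int_{\PGL_2(\A)}\chi(\det y)\,h(y)\,dy. \]
By Poisson summation for $F^\times/F^{\times2}\subset\A^\times/\A^{\times2}$ and by $(*)$, this is a positive multiple of $\prod_v\ell_v(h_v)$. Likewise $\ell_w(g)$ is a positive multiple of the sum of the local integrals over all $\chi_w$ with $\chi_w^2=1$. These are positive for unramified $\chi_w$ and zero for ramified $\chi_w$.
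\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be an absolutely simple adjoint group over a number field $F$, not of type $A$, and let $S_0$ be a finite set of finite places. Then $G(\A)$ has infinitely many cuspidal automorphic representations of Saito--Kurokawa type which are supercuspidal at every place of $S_0$.
\end{theorem}

\begin{proof}
We may assume that $S_0$ is not empty. Take $\fp\in S_0$, choose $v_1,v_2,u,w$ outside $S_0$ as in Section \ref{sec:5}, and let $S\supset S_0$. We choose the functions as follows.
\begin{itemize}
\item At $\fp$ take $f_m$ and $h_m$ from Proposition \ref{prop:sc}, with $m$ variable.
\item At the archimedean places take the functions of Lemma \ref{lem:arch}.
\item At $v_1$ and $v_2$ take a fixed function from Proposition \ref{prop:sc} and project it to the summand of $H$. This does not change the stable orbital integrals of its transfer to $H$.
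\item At the other finite places of $S\setminus\{u,w\}$ take fixed functions from Proposition \ref{prop:sc}.
\end{itemize}
Then $\ell_v(h_v)\neq0$ for all $v\neq u,w$.

In type $B$ we enlarge $S$ as follows. The classes in $F^\times/F^{\times2}$ of even valuation outside $S$ form a finite group. Choose finitely many new places such that each nontrivial class of this group is a nonsquare at one of them. At these places take functions from Proposition \ref{prop:sc} with very small support. Then $(*)$ holds for every $h^\lambda\circ\lambda$.

We have $\tr(h^\lambda\,|\,\cA_\lambda)=\tr(h^\lambda\circ\lambda\,|\,\cA_1)$, and Lemma \ref{lem:asy} applies to $h^\lambda\circ\lambda$. The components of this function at $u$ and $w$ are $e_{I_H}$ and $g$. By \eqref{eq:ellaut} and the relation $\prod_{v\neq u,w}\varepsilon_v(\lambda)=1$, the main term does not depend on $\lambda$. Therefore
\begin{equation}\label{eq:asy}
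\sum_{\lambda\in\Lambda}\tr(h^\lambda\,|\,\cA_\lambda)=(C_2+o(1))\,|t|^{d+3},\qquad C_2\neq0.
\end{equation}

So for every large $m$ there is a pair $(\nu,c)$ for which the right side of Theorem \ref{thm:id} is nonzero. Hence there is a cuspidal $\pi$ of Saito--Kurokawa type with $\tr\pi_v(f_v)\neq0$ for all $v\in S_0$. These components are supercuspidal. By Proposition \ref{prop:sc}(3), infinitely many distinct components $\pi_\fp$ arise as $m$ varies.
\end{proof}

\begin{corollary}\label{cor:main}
Every absolutely almost simple group $G'$ over a number field which is not of type $A$ has infinitely many infinite-dimensional cuspidal automorphic representations that are nontempered at almost all places.
\end{corollary}

\begin{proof}
Let $G$ be the adjoint group of $G'$, and let $\pi$ be one of the representations just constructed. The pullbacks to $G'(\A)$ of the forms in $\pi$ span a nonzero space of cusp forms. Let $\pi'$ be an irreducible summand of it. Each $\pi'_v$ is a constituent of the pullback of $\pi_v$, and the image of $G'(F_v)$ in $G(F_v)$ is normal of finite index. Hence $\pi'_v$ is nontempered for almost all $v$. Also $\pi'_\fp$ is supercuspidal, so it is infinite-dimensional, because a $p$-adic simple group not of type $A$ is isotropic. Only finitely many $\pi_\fp$ can give the same $\pi'_\fp$.
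\end{proof}

\section{Cuspidal cohomology}\label{sec:7}

From now on $F$ is totally real and $G(F_v)$ has a compact maximal torus for every real $v$. By Lemma \ref{lem:21}(1) the same is true of $H$ and $J$. Let $2b_v$ be the dimension of the symmetric space of $G(F_v)$. Let $\rho$ and $\rho_H$ be the half sums of the positive roots of $G$ and $H$.

The quotient of $H(F_v)$ by the image of $\SL_2(F_v)$ is $J(F_v)$, or $\{\pm1\}\times J(F_v)$ in type $B$. Let $\cD_v$ be the finite set of its discrete series representations whose pullback to $H(F_v)$ has infinitesimal character in $W\rho$.

The set $\cD_v$ is not empty. Indeed, $\alpha$ is conjugate to a simple root, so there is an $H$-dominant $\nu'\in W\rho$ with $\langle\nu',\alpha^\vee\rangle=1$. We have $\rho-\rho_H=\frac12(\mathsf h-2)\alpha$, where the Coxeter number $\mathsf h$ is even. So $\nu'-\rho_H$ is a character of $T$ orthogonal to $\alpha^\vee$. It is thus a dominant weight of $J$, and it gives a packet of discrete series in $\cD_v$.

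Write $\deg(\tau)$ for the formal degree, and put
\[ \ell'_v(h)=\sum_{\tau\in\cD_v}\deg(\tau)\tr\tau(h). \]
This distribution is stable, since formal degrees are constant on packets. It is invariant under twisting by characters of $H(F_v)$. Hence it satisfies \eqref{eq:ellaut}.

\begin{lemma}\label{lem:real}
For each real $v$ there are an irreducible representation $\pi_v^+$ of $G(F_v)$ and a test function $f_v$, with transfer $h_v$, such that:
\begin{enumerate}
\item $\ell'_v(h_v)\neq0$;
\item $\pi_v^+$ is the only irreducible representation of infinitesimal character $\rho$ on which $f_v$ has nonzero trace;
\item if $G(F_v)$ is compact, then $\pi_v^+$ is trivial;
\item if $G(F_v)$ is noncompact and $\pi_v^+$ is unitary, then $H^i(\fg,K_v^0;\pi_v^+)\neq0$ for $i=b_v\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $G(F_v)$ is compact, and take $f_v=1$. A stable character of $H(F_v)$ vanishes on $h_v$ unless its infinitesimal character lies in $W\rho$. So $\ell'_v(h_v)=\ell_v(h_v)$, by the Plancherel formula for the quotient group.

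In \eqref{eq:ell} only the elliptic elements $y=\alpha^\vee(e^{\sqrt{-1}\,x})$ contribute. Each of them matches a single class $\gamma$ in $G(F_v)$. Let $R_1$ be the set of positive roots of $G$ which are not roots of $H$. Our $L$-embedding does not shift infinitesimal characters. The transfer factor on the compact torus is therefore a constant multiple of $\prod_{\beta\in R_1}(\beta^{1/2}-\beta^{-1/2})$; see \cite[\S7]{K90}. So $\Delta(y,\gamma)$ is a constant multiple of
\[ \prod_{\beta\in R_1}\sin\bigl(\langle\beta,\alpha^\vee\rangle x/2\bigr). \]
The map $\beta\mapsto-s_\alpha\beta$ is an involution of $R_1$ without fixed points, and it preserves $\langle\beta,\alpha^\vee\rangle$. The product is thus the square of a nonzero real analytic function. Hence $\ell_v(h_v)\neq0$.

Now let $G(F_v)$ be noncompact. The short roots generate the root lattice, so some short root of the compact torus is noncompact. Its Cayley transform shows that $P$ transfers to a parabolic subgroup $P'$ of $G$ over $F_v$. The Levi factor $M'$ of $P'$ is an inner form of $M$.

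For $\tau\in\cD_v$, the composition factors of $\Ind_{P_H}^H(\tau|_M\otimes|\alpha|^{1/2})$ are $\tau$ and discrete series representations. This follows from the case of $\SL_2(\R)$. The transfer from $M$ to $M'$ takes stable discrete series characters to stable discrete series characters, with a sign depending only on $M'$. By Proposition \ref{prop:known}(1), the distribution $f\mapsto\ell'_v(h)$ is therefore a nonzero multiple of
\[ \sum_{\sigma'}n(\sigma')\,\tr\Ind_{P'}^G(\sigma'\otimes|\alpha|^{1/2})\;+\;(\text{a combination of tempered characters}). \]
Here $\sigma'$ runs over a nonempty finite set of discrete series of $M'(F_v)$, and $n(\sigma')>0$.

Let $\pi_v^+$ be the Langlands quotient of one of the induced representations. It is not tempered, so its coefficient in this distribution is nonzero. There are finitely many irreducible representations with infinitesimal character $\rho$, and their characters are linearly independent. We can thus choose $f_v$ satisfying (2), and (1) follows.

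If $\pi_v^+$ is unitary, its constituents under the identity component are modules $A_{\mathfrak q}(0)$ \cite{SR}. Let $L$ be the Levi subgroup attached to $\mathfrak q$. By \cite[Theorem 6.16]{VZ}, the split torus in the Langlands data of $A_{\mathfrak q}(0)$ is a maximal split torus of $L$, and the exponent is the restriction of $\rho_L$. So $L$ has real rank one and $\langle\rho_L,\alpha^\vee\rangle=1$. This forces the noncompact simple factor of $L$ to be locally $\SL_2(\R)$. The cohomology of $A_{\mathfrak q}(0)$ is that of the compact dual $\mathbb P^1(\C)$, shifted so as to be symmetric about $b_v$ \cite{VZ}. This proves (4).
\end{proof}

\begin{theorem}\label{thm:coh}
With the notation of Section \ref{sec:1}, there are $K^\fp$ and $C>0$ such that, for all large $j$ and for $i=b-r,b-r+2,\dots,b+r$, the representations of Saito--Kurokawa type contribute at least $Cq_\fp^{je}$ to $\dim H^i_\cusp(Y_j,\C)$.
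\end{theorem}

\begin{proof}
Use the functions of Lemma \ref{lem:real} at the real places, and those of the proof of Theorem \ref{thm:main} elsewhere. Sum Theorem \ref{thm:id} over all $c$, with $\nu=\rho$ at every real place. We claim that the right side is
\begin{equation}\label{eq:asy2}
(C_3+o(1))\,|t|^{d+3},\qquad C_3\neq0.
\end{equation}

Consider the term $\lambda=1$. Pseudo-coefficients \cite{CD} give, for each real $v$, a function $h'_v$ on $H(F_v)$ with the following traces. It has the same trace as $h_v$ on each member of $\cD_v$, and trace zero on every other tempered representation of the quotient group. Then $\ell_v(h'_v)=\ell'_v(h_v)$. Let $h'$ be obtained from $h^1$ by replacing each real $h_v$ by $h'_v$. Lemma \ref{lem:asy} evaluates $\tr(h'\,|\,\cA_1)$.

The difference between $\tr(h'\,|\,\cA_1)$ and $\sum_c\tr(h^1\,|\,\cA_1(\rho,c))$ involves only cusp forms on $J$ whose archimedean component lies in a fixed finite set of representations outside the discrete series. By Savin's limit multiplicity theorem \cite{Sa}, these components have multiplicity $o(|t|^{-\dim J})$ at the level of our function. The $L^1$-norm of $h_m$ is $O(|t|^{d+3+\dim J})$. So the difference is $o(|t|^{d+3})$. The other $\lambda$ give the same main term, since $\ell'_v$ satisfies \eqref{eq:ellaut}. This proves \eqref{eq:asy2}.

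On the left side we may discard each $c$ whose total contribution is zero. By Theorem \ref{thm:id} and Lemma \ref{lem:real}(2), the remaining nonzero terms come from cuspidal representations $\pi$ of Saito--Kurokawa type with $\pi_\infty=\otimes_v\pi_v^+$. In particular each $\pi_v^+$ is unitary.

There is a constant $j_0$ such that $f_m$ is bi-invariant under $K(\fp^{2m+j_0})$. Its $L^1$-norm is $O(|t|^{\dim G})$. The numbers $a(\pi_w)$ and $\dim\pi_u^I$ are bounded, and they vanish unless $\pi$ has bounded level at $w$ and $u$. Hence there is a fixed $K^\fp$ such that the left side is
\[ O\Bigl(|t|^{\dim G}\sum_\pi m(\pi)\dim\pi_{\mathrm{fin}}^{K^\fp K(\fp^{2m+j_0})}\Bigr), \]
where $\pi$ runs over the representations just described. Now $\dim G-d-3=e$ and $|t|=q_\fp^{-2m}$. By \eqref{eq:asy2}, the last sum is at least a positive constant times $q_\fp^{2me}$.

The sum increases with the level, so a bound $Cq_\fp^{je}$ holds at level $\fp^j$ for all large $j$. Finally,
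\[ H^i_\cusp(Y_j,\C)=\bigoplus_\pi H^i(\fg_\infty,K^0_\infty;\pi_\infty)^{\oplus m(\pi)}\otimes\pi_{\mathrm{fin}}^{K^\fp K(\fp^j)}. \]
By Lemma \ref{lem:real} and the K\"unneth formula, $\otimes_v\pi_v^+$ has nonzero cohomology in each of the stated degrees.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A83} J.~Arthur, A Paley--Wiener theorem for real reductive groups, Acta Math. 150 (1983).
\bibitem{A86} J.~Arthur, On a family of distributions obtained from orbits, Canad. J. Math. 38 (1986).
\bibitem{A88} J.~Arthur, The invariant trace formula II. Global theory, J. Amer. Math. Soc. 1 (1988).
\bibitem{A89} J.~Arthur, Unipotent automorphic representations: conjectures, Ast\'erisque 171--172 (1989).
\bibitem{A96} J.~Arthur, On local character relations, Selecta Math. 2 (1996).
\bibitem{A13} J.~Arthur, The endoscopic classification of representations, AMS Colloq. Publ. 61, 2013.
\bibitem{BP} R.~Beuzart-Plessis, A short proof of the existence of supercuspidal representations for all connected reductive $p$-adic groups, Pacific J. Math. 282 (2016).
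\bibitem{Ca} W.~Casselman, Characters and Jacquet modules, Math. Ann. 230 (1977).
\bibitem{Cl} L.~Clozel, On limit multiplicities of discrete series representations in spaces of automorphic forms, Invent. Math. 83 (1986).
\bibitem{CD} L.~Clozel and P.~Delorme, Le th\'eor\`eme de Paley--Wiener invariant pour les groupes de Lie r\'eductifs, I, Invent. Math. 77 (1984); II, Ann. Sci. \'Ec. Norm. Sup\'er. 23 (1990).
\bibitem{CM} M.~Cossutta and S.~Marshall, Theta lifting and cohomology growth in $p$-adic towers, Int. Math. Res. Not. (2013).
\bibitem{FLM} T.~Finis, E.~Lapid and W.~M\"uller, On the spectral side of Arthur's trace formula: absolute convergence, Ann. of Math. 174 (2011).
\bibitem{Fl} Y.~Flicker, Regular trace formula and base change for $\mathrm{GL}(n)$, Ann. Inst. Fourier 40 (1990).
\bibitem{GG} W.~T.~Gan and N.~Gurevich, CAP representations of $G_2$ and the spin $L$-function of $\mathrm{PGSp}_6$, Israel J. Math. 170 (2009).
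\bibitem{GGJ} W.~T.~Gan, N.~Gurevich and D.~Jiang, Cubic unipotent Arthur parameters and multiplicities of square integrable automorphic forms, Invent. Math. 149 (2002).
\bibitem{Ha} T.~Hales, On the fundamental lemma for standard endoscopy: reduction to unit elements, Canad. J. Math. 47 (1995).
\bibitem{HPS} R.~Howe and I.~Piatetski-Shapiro, A counterexample to the ``generalized Ramanujan conjecture'' for (quasi-)split groups, Proc. Sympos. Pure Math. 33, Part 1 (1979).
\bibitem{I} T.~Ikeda, On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$, Ann. of Math. 154 (2001).
\bibitem{IY} T.~Ikeda and S.~Yamana, On the lifting of Hilbert cusp forms to Hilbert--Siegel cusp forms, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020); arXiv:1512.08878.
\bibitem{KY} H.~Kim and T.~Yamauchi, Cusp forms on the exceptional group of type $E_7$, Compos. Math. 152 (2016).
\bibitem{K86} R.~Kottwitz, Stable trace formula: elliptic singular terms, Math. Ann. 275 (1986).
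\bibitem{K88} R.~Kottwitz, Tamagawa numbers, Ann. of Math. 127 (1988).
\bibitem{K90} R.~Kottwitz, Shimura varieties and $\lambda$-adic representations, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem{KS} R.~Kottwitz and D.~Shelstad, Foundations of twisted endoscopy, Ast\'erisque 255 (1999).
\bibitem{Lab} J.-P.~Labesse, Cohomologie, stabilisation et changement de base, Ast\'erisque 257 (1999).
\bibitem{L} R.~Langlands, Les d\'ebuts d'une formule des traces stable, Publ. Math. Univ. Paris VII 13 (1983).
\bibitem{LS87} R.~Langlands and D.~Shelstad, On the definition of transfer factors, Math. Ann. 278 (1987).
\bibitem{LS90} R.~Langlands and D.~Shelstad, Descent for transfer factors, in The Grothendieck Festschrift II, Birkh\"auser, 1990.
\bibitem{Li} J.-S.~Li, Nonvanishing theorems for the cohomology of certain arithmetic quotients, J. Reine Angew. Math. 428 (1992).
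\bibitem{MS} S.~Marshall and S.~W.~Shin, Endoscopy and cohomology in a tower of congruence manifolds for $\mathrm U(n,1)$, Forum Math. Sigma 7 (2019).
\bibitem{MW} C.~M{\oe}glin and J.-L.~Waldspurger, Stabilisation de la formule des traces tordue, Progr. Math. 316--317, Birkh\"auser, 2016.
\bibitem{N} B.~C.~Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, Publ. Math. IH\'ES 111 (2010).
\bibitem{PS} I.~Piatetski-Shapiro, On the Saito--Kurokawa lifting, Invent. Math. 71 (1983).
\bibitem{RS} S.~Rallis and G.~Schiffmann, Theta correspondence associated to $G_2$, Amer. J. Math. 111 (1989).
\bibitem{SR} S.~Salamanca-Riba, On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case, Duke Math. J. 96 (1999).
\bibitem{Sa} G.~Savin, Limit multiplicities of cusp forms, Invent. Math. 95 (1989).
\bibitem{Sh} D.~Shelstad, $L$-indistinguishability for real groups, Math. Ann. 259 (1982).
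\bibitem{VZ} D.~Vogan and G.~Zuckerman, Unitary representations with non-zero cohomology, Compos. Math. 53 (1984).
\bibitem{W} J.-L.~Waldspurger, Le lemme fondamental implique le transfert, Compos. Math. 105 (1997).
\bibitem{Y} S.~Yamana, The CAP representations indexed by Hilbert cusp forms, arXiv preprint, September 2016.
\end{thebibliography}

\end{document}
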